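\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newcommand\sss{\subsubsection}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\Qbar{\overline{\QQ}}
\newcommand\Qlbar{\overline{\QQ}_\ell}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Rep{\mathrm{Rep}}
\newcommand\Bun{\mathrm{Bun}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\IC{\mathrm{IC}}
\newcommand\tr{\mathrm{tr}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\cV{\mathcal{V}}
\newcommand\dG{\widehat{G}}
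\newcommand\dT{\widehat{T}}
\newcommand\wt{\widetilde}

\title{Reductive groups and motivic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F80; Secondary: 14D24, 14F20}
\keywords{Algebraic monodromy groups, potential automorphy, Hecke eigensheaves}

\begin{document}

\begin{abstract}
We show that every reductive group, connected or not, is the algebraic monodromy group of an $\ell$-adic Galois representation occurring in the cohomology of smooth projective varieties over a number field. Over any given number field containing a CM field, we determine exactly which connected reductive groups occur.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Monodromy groups of motives}
Let $K$ be a number field with absolute Galois group $\Gal_K$. We call a continuous $\Qlbar$-representation of $\Gal_K$ \emph{motivic} if each of its irreducible constituents is a constituent of some $H^i(X_{\overline K},\Qlbar)(j)$, with $X$ smooth and projective over $K$. Let $G$ be a reductive group over $\Qbar$, possibly disconnected. We say that $G$ \emph{occurs over $K$} if for every prime $\ell$ there is a continuous homomorphism $\Gal_K\to G(\Qlbar)$ with Zariski dense image whose composition with a faithful representation of $G$ is motivic.

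Serre \cite[8.8]{Se94} asked whether $G_2$ and $E_8$ are motivic Galois groups. The $\ell$-adic form of his question asks which groups occur in the above sense, and it has been studied one family of groups at a time. Dettweiler and Reiter \cite{DR} obtained $G_2$. Yun \cite{Yun14a} obtained $G_2$, $E_8$ and the adjoint group of type $E_7$. Boxer, Calegari, Emerton, Levin, Madapusi Pera and Patrikis \cite{BCE} obtained the simply connected group of type $E_6$ over CM fields, and Tang \cite{Ta20} obtained certain spin groups over $\QQ$. Families with monodromy $E_6$ were recently found by Kr\"amer, Litt and Maculan \cite{KLM}.

Two further methods apply to many groups, but each gives less than we ask for. Deformation theory produces representations with dense image (\cite{Pa16}, \cite{Ta19}, \cite{FKP}), which are not known in general to be motivic. A family of varieties with geometric monodromy group $G$ can be specialized, but the resulting Galois groups may have a larger center than $G$: elliptic curves give $\GL_2$ and never $\SL_2$.

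\subsection{Main results}
We answer the $\ell$-adic form of Serre's question for all reductive groups.

\begin{theorem}[see \S\ref{ss:general}]\label{th:general}
Every reductive group over $\Qbar$, connected or not, occurs over some CM field.
\end{theorem}

For connected groups we can prescribe the field. By a CM field we always mean a totally imaginary one.

\begin{theorem}[see \S\ref{ss:connected}]\label{th:connected}
Let $K$ be a number field containing a CM field, and let $2d$ be the degree of its largest CM subfield. A connected reductive group $G$ occurs over $K$ if and only if $\dim Z(G)\le d+1$.
\end{theorem}

In particular every connected semisimple group occurs over every imaginary quadratic field. This includes the simply connected group of type $E_7$ and all spin and half-spin groups.

\subsection{The constructions}
For groups with minuscule representations (\S\ref{s:min}) we follow the strategy of \cite{BCE}: deform a residual representation with values in the normalizer of a torus, prove potential automorphy, and control the resulting compatible system by Steinberg places. Residual representations of this kind also appear in \cite{Ta19}. We start from an Artin representation which is available in all types and is compatible with any finite group of pinned automorphisms. We deform it by the theorem of Fakhruddin, Khare and Patrikis \cite{FKP}, and we give a uniform proof that the monodromy group is independent of $\ell$.

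For $G_2$, $F_4$ and $E_8$ we specialize local systems on $\PP^1-\{0,1,\infty\}$. Those of types $G_2$ and $E_8$ are Yun's. That $F_4$ occurs over $\QQ$ is stated in \cite{Yun14b}. It also follows from the rigid triple of \cite{GLY} and the main theorem of F\ae rgeman's preprint \cite{Fa24}, whose proof relies on results announced there as forthcoming. To keep our theorems unconditional we construct a local system of type $F_4$ in \S\ref{s:F4}. We modify Yun's automorphic datum by a Kummer sheaf of order $13$. As in the work of Jakob and Yun \cite{JY}, the Kummer sheaf excludes the points whose automorphism groups contain suitable tori. Four simple objects remain, and we extract their eigenvalues by \cite[Appendix A]{JY}. Rationality and Zariski density both come from the action of a Coxeter element.

\subsection{Questions for further study}
\begin{enumerate}
\item Our results concern $\ell$-adic monodromy groups. We do not show that the tensors defining $G$ are algebraic or motivated cycles, so we do not determine motivic Galois groups in the sense of Andr\'e.
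\item Which connected groups occur over a field with no CM subfield? Further restrictions are expected. For instance, the Fontaine--Mazur conjectures predict that $\SL_2$ does not occur over $\QQ$.
\end{enumerate}

\subsection{Notation and preliminaries}

\sss{Motivic representations}\label{sss:mot}
We fix embeddings of $\Qbar$ into $\mathbb C$ and into each $\Qlbar$. Motivic representations are stable under subquotients, duals and tensor products. A representation is motivic if and only if its restriction to an open subgroup is, because it embeds into the induction of that restriction. By resolution of singularities, the compactly supported cohomology of any variety is motivic. The $\ell$-adic characters attached to algebraic Hecke characters are motivic \cite[Ch.~I]{Sch}.

\sss{Pinned groups}\label{sss:pin}
Let $G$ be a split simply connected semisimple group with a pinning $(T,B=TN,\{x_\alpha\})$. Let $\Phi$ be its root system and $W$ its Weyl group. The elements $\dot s_\alpha=x_\alpha(1)x_{-\alpha}(-1)x_\alpha(1)$, for $\alpha$ simple, generate the Tits group $\wt W$, an extension of $W$ by $T[2]$.

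Let $\theta$ be the Chevalley involution, which acts on each simple root $\SL_2$ by inverse transpose. It inverts $T$, fixes $\wt W$ pointwise and commutes with pinned automorphisms. Its fixed subgroup has dimension $\dim G/B$. Every irreducible representation of $G$ carries a nondegenerate \emph{symmetric} form, the contravariant form, satisfying $\langle gv,\theta(g)v'\rangle=\langle v,v'\rangle$.

\section{Groups with minuscule representations}\label{s:min}
In this section $G$ is as in \S\ref{sss:pin} and has no factor of type $G_2$, $F_4$ or $E_8$. A finite group $\Gamma$ acts on $G$ by pinned automorphisms.

\subsection{The setup}

\sss{}\label{sss:V}
Let $\cV$ be the set consisting of the following representations of the simple factors of $G$:
\begin{itemize}
\item in type $A$, the standard representation and its dual;
\item in type $B$, the spin representation, and in type $C$, the standard one;
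\item in type $D$, the vector representation and both half-spin representations;
\item in types $E_6$ and $E_7$, the irreducible representations of dimensions $27$ and $56$.
\end{itemize}
They are minuscule and their sum is faithful. The group $\Aut(G)$ permutes $\cV$, and an automorphism fixing every member of $\cV$ is inner.

\sss{}\label{sss:data}
Let $K$ be a CM field with maximal totally real subfield $F$. Suppose we are given
\begin{itemize}
\item a $\Gamma$-stable subgroup $\Lambda\subset\wt W$ which is transitive on the weights of each $V\in\cV$;
\item a surjection $\varphi:\Gal_F\to\Lambda\rtimes\Gamma$ which kills all complex conjugations.
\end{itemize}
Let $L^+/F$ be the resulting totally real extension with group $\Gamma$, and put $L=L^+K$. Then $L$ is a CM field and $\Gal(L/K)=\Gamma$.

\begin{prop}\label{p:min}
For every $\ell$ there is a motivic homomorphism $\rho_\ell:\Gal_L\to G(\Qlbar)$ with Zariski dense image and with the following property. If $\sigma\in\Gal_K$ has image $\gamma\in\Gamma$, then $\tau\mapsto\rho_\ell(\sigma\tau\sigma^{-1})$ is $G$-conjugate to $\gamma\circ\rho_\ell$.
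\end{prop}

The proof occupies the rest of this section.

\subsection{Deforming an Artin representation}

\sss{}
Put $H=G\rtimes(\Gamma\times\langle\theta\rangle)$. Choose an odd integer $m$ such that the weights of each $V\in\cV$ have distinct restrictions to $T[m]$, and consider the finite group
\[
\Delta=T[m]\rtimes\big((\Lambda\rtimes\Gamma)\times\langle\theta\rangle\big)\subset H(\ZZ[\zeta_m]).
\]
The map $\varphi$ and the character of $K/F$ give a surjection $\Gal_F\to\Delta/T[m]$. Split embedding problems with abelian kernel over number fields have surjective solutions \cite[\S9.6]{NSW}. Hence this map lifts to a surjection $\rho_0:\Gal_F\to\Delta$. Let $M$ be the field it cuts out.

Choose a large prime $p$ which splits completely in $M$, does not divide $|\Delta|$, and satisfies $p\ge2(\dim V+1)$ for all $V\in\cV$. Let $\bar\rho$ be a reduction of $\rho_0$ modulo $p$. It has the following properties.
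\begin{enumerate}
\item A complex conjugation maps to $t\theta$ for some $t\in T[m]$, and $t\theta$ is $T[m]$-conjugate to $\theta$. Thus $\bar\rho$ is odd in the sense of \cite{FKP}.
\item The image of $\Gal_{L(\zeta_p)}$ is $T[m]\Lambda$. This group separates the weight lines of each $V\in\cV$ and permutes them transitively. So it acts absolutely irreducibly on each $V$ modulo $p$, and it lies in no proper parabolic subgroup of $G$.
\end{enumerate}

\sss{The lifting theorem}
Let $S$ be a finite set of finite places of $F$ containing the places above $p$ and those ramified in $M$. Suppose that for each $v\in S$ we are given a lift $\rho_v$ of $\bar\rho|_{\Gal_{F_v}}$, which for $v\mid p$ is de Rham with regular Hodge--Tate cocharacters. For $p$ large in terms of $H$, properties (1) and (2) allow us to apply \cite[Theorem A]{FKP}. It gives a geometric lift
\[
\rho:\Gal_F\to H(\overline{\ZZ}_p)
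\]
of $\bar\rho$ such that $\rho(\Gal_L)$ is Zariski dense in $G$. For $v\in S$ we may moreover require that $\rho|_{\Gal_{F_v}}$ be congruent to an integral conjugate of $\rho_v$ modulo any given power of $p$. We may also require that it lie on a given irreducible component through $\rho_v$ of the generic fiber of the local lifting ring, taken with fixed inertial and Hodge type if $v\mid p$.

\sss{Local conditions}\label{sss:local}
At the places ramified in $M$ we take $\rho_v=\rho_0|_{\Gal_{F_v}}$.

At $v\mid p$ the representation $\bar\rho$ is trivial. Let $\nu$ be a regular cocharacter of $T$ which separates the weights of each $V\in\cV$. We take $\rho_v=\nu\circ\epsilon^{p-1}$, where $\epsilon$ is the cyclotomic character. In the generic fiber of the semistable lifting ring, the crystalline locus is smooth and is a union of irreducible components \cite[\S3.3]{BG}. We choose the crystalline component through $\rho_v$, which is geometrically irreducible. For any representation $V$ of $G$, the representations $V\circ\rho|_{\Gal_{F_v}}$ and $V\circ\rho_v$ then lie on a common component of the crystalline lifting ring for $\GL(V)$. The second is a sum of characters, so the first is potentially diagonalizable in the sense of \cite[\S1.4]{BLGGT}.

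Finally we add to $S$ two places $v_1,v_2$ of different residue characteristics which split completely in $M(\zeta_p)$. Let $v$ be one of them, $q$ its norm, and $\sqrt q\in1+p\ZZ_p$. Let $e$ be the sum of the simple root vectors and $\kappa$ the sum of the positive coroots. We let $\rho_v$ send an arithmetic Frobenius to $\kappa(\sqrt q)$ and a generator of tame inertia to $\exp(pe)$. The eigenvalues of inertia are constant on components, and regularity is an open condition. Hence, for a sufficiently close congruence, $\rho$ sends a generator of tame inertia at $v_1$ and at $v_2$ to a regular unipotent element of $G$.

\subsection{Compatible systems}

\sss{}
For $V\in\cV$ put $r_V=V\circ\rho|_{\Gal_L}$. Let $c\in\Gal_{L^+}$ be a complex conjugation. As $p$ is odd, $\rho(c)$ is $G$-conjugate to $\rho_0(c)$, hence to $\theta$. The contravariant form therefore gives a nondegenerate symmetric pairing with
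\[
\langle r_V(\tau)x,r_V(c\tau c)y\rangle=\langle x,y\rangle,\qquad\tau\in\Gal_L.
\]
So $r_V$ is polarized and totally odd. It is potentially diagonalizable above $p$ with distinct Hodge--Tate weights, and $\bar r_V|_{\Gal_{L(\zeta_p)}}$ is irreducible. Also $\zeta_p\notin L$ and $p\ge2(\dim V+1)$.

These are the hypotheses of \cite[Corollary 4.5.2 and Theorem 5.5.1]{BLGGT}. Consequently, over some CM extension of $L$, the representation $r_V$ is attached to a regular algebraic conjugate self-dual cuspidal representation $\pi_V$. Moreover $r_V$ belongs to a strictly compatible system $\{r_{V,\lambda}\}$ of semisimple representations of $\Gal_L$. In particular the Frobenius-semisimple Weil--Deligne representation at a place $w$ is independent of $\lambda$, as long as $\lambda$ and $w$ have different residue characteristics. We use one coefficient field for all $V$.

\begin{lemma}\label{l:motivic}
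Every $r_{V,\lambda}$ is motivic.
\end{lemma}
\begin{proof}
By local-global compatibility, $\pi_V$ is a twist of the Steinberg representation at the places above $v_1$. So the construction of \cite[Theorem VII.1.9]{HT} applies to it. After restriction to an open subgroup and a twist by an algebraic Hecke character, $r_{V,\lambda}$ occurs in the cohomology of a projective unitary Shimura variety with coefficients in an algebraic representation. Up to a Tate twist, this is a summand of the cohomology of a power of the universal abelian scheme. We conclude by \S\ref{sss:mot}.
\end{proof}

\subsection{Independence of $\ell$}
We view $G$ as a subgroup of $\prod_{V\in\cV}\GL(V)$.

\begin{lemma}\label{l:recog}
Let $G'\subset\prod\GL(V)$ be a connected reductive subgroup with maximal torus $T$. Suppose that $G'$ contains a unipotent element whose Jordan type on each $V$ is that of a regular unipotent element of $G$. Then $G'$ is conjugate to $G$ in $\prod\GL(V)$.
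\end{lemma}
\begin{proof}
Let $\Phi'$ be the root system of $G'$ and let $\alpha\in\Phi'$. Then $\alpha$ is a difference of two weights of some $V$, so it lies in the root lattice of the corresponding simple factor $G_j$. The reflection $s_\alpha$ preserves the set of weights of each member of $\cV$. It must therefore fix the weights belonging to the other factors. So $\alpha^\vee$ is a cocharacter of $T\cap G_j$, that is, an element of the coroot lattice of $G_j$. Also $s_\alpha$ preserves the $W$-invariant form $\sum\mu\otimes\mu$, where $\mu$ runs over the weights of $V$. Hence $\alpha^\vee=2\alpha/(\alpha,\alpha)$ and $(\alpha,\alpha)(\alpha^\vee,\alpha^\vee)=4$.

In the simply-laced case both vectors lie in the even root lattice, so $(\alpha,\alpha)=2$ and $\alpha$ is a root. In type $B_n$ we have $\alpha\in\ZZ^n$ and $(\alpha^\vee,\alpha^\vee)\ge2$, so $(\alpha,\alpha)\le2$ and again $\alpha$ is a root. Type $C_n$ is dual to this. Thus $\Phi'\subset\Phi$, with the same coroots.

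Fix a factor $G_j$ with roots $\Phi_j$, and a member $V\in\cV$ belonging to it. Since $V$ is minuscule, the number
\[
a=\#\{\alpha\in\Phi:\langle\mu,\alpha^\vee\rangle=1\}
\]
is the same for all weights $\mu$ of $V$, and the largest Jordan block of a regular unipotent element of $G$ on $V$ has size $a+1$. On the other hand, the Jordan blocks of any unipotent element of $G'$ have size at most
\[
1+\max_\mu\sum_{\alpha\in\Phi'^+}\langle\mu,\alpha^\vee\rangle
\le1+\max_\mu\#\{\alpha\in\Phi':\langle\mu,\alpha^\vee\rangle=1\}.
\]
So for some $\mu$ the system $\Phi'$ contains the set $R$ of all roots not orthogonal to $\mu$. The span of $R$ is stable under every reflection in $W$, hence contains $\Phi_j$. Given $\beta\in\Phi_j-R$, choose $\alpha\in R$ not orthogonal to $\beta$. Then $s_\alpha\beta\in R$, so $\beta\in\Phi'$. This proves $\Phi'=\Phi$.

There is therefore an isomorphism $G\to G'$ which is the identity on $T$. It preserves the character of each $V$, so it is induced by an element of $\prod\GL(V)$.
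\end{proof}

\begin{proof}[Proof of Proposition \ref{p:min}]
Choose $\lambda\mid\ell$, and let $G'$ be the Zariski closure of the image of $(r_{V,\lambda})_{V\in\cV}$. It is reductive. It is connected, because the component group in a compatible system is independent of $\lambda$ (Serre; see \cite[Lemma 5.3.1]{BLGGT}).

Consider the map which sends an element of $\prod\GL(V)$ to its tuple of characteristic polynomials. The Zariski closure of the images of the Frobenius elements is the image of $T$, and it is also the image of a diagonal maximal torus $T'$ of $G'$. Taking preimages in the diagonal torus, we see that $T'$ and $T$ differ by a permutation of the coordinates of each $V$. So we may assume $T'=T$.

One of $v_1,v_2$ does not divide $\ell$, and strict compatibility above it provides the unipotent element required in Lemma \ref{l:recog}. After conjugation, $(r_{V,\lambda})_V$ is thus a homomorphism $\rho_\ell:\Gal_L\to G(\Qlbar)$ with dense image. It is motivic by Lemma \ref{l:motivic}.

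Let $\sigma\in\Gal_K$ have image $\gamma$. Since $\rho(\sigma)\in G\gamma$, we have $r_V(\sigma\cdot\sigma^{-1})\cong r_{V\circ\gamma}$. By the Chebotarev density theorem the same holds at $\lambda$. Hence $\rho_\ell(\sigma\cdot\sigma^{-1})$ and $\gamma\circ\rho_\ell$ are conjugate under $\prod\GL(V)$. The conjugating element normalizes $G$ and induces an automorphism fixing every member of $\cV$. This automorphism is inner by \S\ref{sss:V}.
\end{proof}

\section{A local system of type $F_4$}\label{s:F4}
Let $U=\PP^1_\QQ-\{0,1,\infty\}$. We call a local system on $U_{\Qbar}$ \emph{geometric} if each of its irreducible constituents is, on a dense open subset, a constituent of $R^if_!\Qlbar$ for some morphism of varieties $f:Y\to U_{\Qbar}$. In this section $G$ is the split group of type $F_4$ over $\QQ$. Its dual group $\dG\supset\dT$ over $\Qlbar$ is again of type $F_4$.

\begin{theorem}\label{th:F4}
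For every $\ell$ there is a $\dG$-local system $E$ on $U$ with Zariski dense geometric monodromy, such that $E(V)$ is geometric for all $V\in\Rep(\dG)$.
\end{theorem}

Until the last step of the proof, all sheaves live over $\Qbar$.

\subsection{The automorphic datum}

\sss{Coxeter elements}\label{sss:cox}
The elements of order $12$ in $W$ are the Coxeter elements. Their characteristic polynomial is $X^4-X^2+1$. So a Coxeter element has no nontrivial fixed point on $T$ or $\dT$, and it preserves no nontrivial proper subtorus. Its orbits on the roots have size $12$.

The exponents of $W$ are $1,5,7,11$. Hence $\dT$ has $12\cdot8\cdot6\cdot2=|W|$ regular elements of order $13$, and they form a single $W$-orbit. Fix a primitive root $b$ modulo $13$. For such an element $\chi$, the element of $W$ sending $\chi$ to $\chi^b$ has order $12$. Replacing $\chi$ by a conjugate, we may assume that
\begin{equation}\label{cchi}
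c\chi=\chi^b,\qquad c=s_1s_2s_3s_4.
\end{equation}
An element $\eta\in\dT$ of finite order defines a Kummer sheaf $\cK_\eta$ on $T$. Regularity of $\chi$ says that the pullback of $\cK_\chi$ along every coroot has order $13$.

\sss{The moduli stack}
We regard $\theta$ as an element of $G(\QQ)$. Its centralizer $J$ is a form of $(\SL_2\times\mathrm{Sp}_6)/\mu_2$. Let $\wt J\to J$ be the simply connected double cover.

Let $\Bun$ classify $G$-bundles on the projective $z$-line which are equivariant under $z\mapsto-z$, with involution conjugate to $\theta$ in the fibers at $0$ and $\infty$, and which are equipped with a $B$-reduction at $z=1$. This is the stack used in \cite{Yun14a}. In the coordinate $t=z^2$, it classifies $G$-bundles with Iwahori level at $1$ and with parahoric levels at $0$ and $\infty$ whose Levi quotients are $J$.

Let $\wt\Bun\to\Bun$ classify in addition an $N$-reduction at $1$ and a lift of the $J$-torsor at $0$ to $\wt J$. For $\chi\in\dT$ regular of order $13$, let $\cD(\chi)$ be the derived category of $(T,\cK_\chi)$-equivariant complexes on $\wt\Bun$ on which $\ker(\wt J\to J)$ acts by the sign character. Let $\cP(\chi)$ be its category of perverse objects.

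\sss{The open point}\label{sss:A}
The trivial bundle with involution $\theta$ and Borel subgroup $B$ is an open point of $\Bun$, with automorphism group $A=T[2]$. Let $\wt A\subset\wt J$ be the preimage of $A$. The commutator of lifts of $t\in A$ and $\alpha^\vee(-1)$ is $\alpha(t)$ if $\alpha$ is a long root, and is trivial if $\alpha$ is short; see \cite{ABPTV}. Let $A_0\cong(\ZZ/2)^2$ be the image in $A$ of the center of $\wt A$. Then long roots are trivial on $A_0$, and $\alpha^\vee(-1)\in A_0$ for short roots $\alpha$.

Let $\Pi$ be the set of irreducible representations of $\wt A$ which do not factor through $A$. They all have the same dimension and are determined by their central characters. Tensoring with characters of $A$ makes $\Pi$ a torsor under $\mathrm{Hom}(A_0,\pm1)$.

\begin{lemma}\label{l:clean}
Every other point of $\Bun$ has a subgroup $\Gm$ of automorphisms which maps to $T$ by a coroot at $z=1$.
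\end{lemma}
\begin{proof}
By the Birkhoff decomposition, the underlying equivariant bundle is induced from a $T$-bundle of some degree $\lambda\in X_*(T)$, with involution given at $0$ by some $\iota\in T[2]$. Let $G_\lambda N_\lambda$ be the parabolic subgroup defined by $\lambda$. The automorphism group contains the constant subgroup $G_\lambda^\iota$. For $\langle\alpha,\lambda\rangle>0$ it also contains $x_\alpha(h(z))$, where $h$ is any polynomial of degree at most $\langle\alpha,\lambda\rangle$ with $h(-z)=\alpha(\iota)h(z)$. The values of these automorphisms at $z=1$ generate $N_\lambda$.

We may therefore assume that the Borel subgroup $B'$ at $z=1$ meets $G_\lambda$ in a Borel subgroup. Then $B'$ contains an $\iota$-stable maximal torus $S$ of $G_\lambda$, and $S^\iota$ consists of automorphisms of our point. The element $\iota$ acts on $S$ by an element $w$ of the Weyl group with $w^2=1$ and $w\lambda=\lambda$.

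If $w=-1$, then $\lambda=0$ and $\iota(B')$ is opposite to $B'$, so we are at the open point. Otherwise $-w$ is a nonempty product of orthogonal reflections, and $w$ fixes a coroot.
\end{proof}

It follows that the stalks and costalks of objects of $\cD(\chi)$ vanish outside the open point. Thus $\cP(\chi)$ is semisimple, and its simple objects are the clean extensions $\cA_\delta$ indexed by $\delta\in\Pi$.

\subsection{Eigen local systems}
Let $\mathbf T_V$ be the geometric Hecke operator over $U$ attached to $V\in\Rep(\dG)$.

\begin{lemma}\label{l:hecke}
We have $\mathbf T_V(\cA_\delta)\cong\bigoplus_{\delta'\in\Pi}E(V)_{\delta,\delta'}\boxtimes\cA_{\delta'}$, where the $E(V)_{\delta,\delta'}$ are semisimple geometric local systems placed in degree $0$.
\end{lemma}
\begin{proof}
We use the argument of \cite[\S4.1]{HNY}. By Lemma \ref{l:clean} there is such a decomposition with complexes $E(V)_{\delta,\delta'}$. The twisted product of $\cA_\delta$ and $\IC_V$ on the Hecke stack is universally locally acyclic over $U$, and we push it forward along a proper map. Hence these complexes have lisse cohomology sheaves, which are semisimple by the decomposition theorem.

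Let $x\in U$, and let $\Gr^\circ_x$ be the locus of modifications at $x$ of the open point which are again isomorphic to it. It is the quotient by $A$ of the group of automorphisms of the open point over $\PP^1-\{x\}$, so it is ind-affine. Up to the shift in $\cA_\delta$, the stalk of $\mathbf T_V(\cA_\delta)$ at $x$ and the open point is $H^*_c(\Gr_x^\circ,\IC_V\otimes\mathcal L)$, where $\mathcal L$ is a local system with finite monodromy. Since $\cA_\delta$ is clean, this stalk also equals $H^*(\Gr_x^\circ,\IC_V\otimes\mathcal L)$. By Artin vanishing it is concentrated in degree $0$.

Finally, stratify the family $\Gr^\circ\to U$ by spherical orbits and pass to finite covers which trivialize $\mathcal L$. This shows that $E(V)_{\delta,\delta'}$ is geometric.
\end{proof}

\sss{}\label{sss:JY}
Iterated Hecke operators now make $\cP(\chi)$ a factorizable $\Rep(\dG)$-module category, with coefficients in the semisimple Tannakian category generated by the $E(V)_{\delta,\delta'}$; compare \cite[\S4]{JY}. Semisimple categories of this kind with finitely many simple objects are classified in \cite[\S A.4]{JY}. Each is a direct sum of indecomposable ones. To an indecomposable summand $\cP'$ is attached a semisimple $\dG$-local system $E$, unique up to isomorphism, together with an action $\bullet$ of $\Rep(\Aut(E))$ on $\cP'$ such that
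\begin{equation}\label{eigen}
\mathbf T_V(\cA)\cong\bigoplus_{\mathcal E}\mathcal E\boxtimes\big([E(V):\mathcal E]\bullet\cA\big),\qquad\cA\in\cP'.
\end{equation}
Here $\mathcal E$ runs over irreducible local systems and $[E(V):\mathcal E]$ is the multiplicity space.

We write $E_{\chi,\delta}$ for the local system attached to the summand containing $\cA_\delta$. By \eqref{eigen} and Lemma \ref{l:hecke}, each $E_{\chi,\delta}(V)$ is geometric.

\subsection{Local monodromy}

\sss{}\label{sss:eps}
For $x\in\{0,1,\infty\}$, let $\Bun_x$ be obtained from $\Bun$ by refining the level at $x$ to an Iwahori subgroup. On the corresponding $T$-torsor, the pullback of $\cA_\delta$ is $(T,\cK_{\eta_x})$-equivariant, where
\[
\eta_0=\varepsilon,\qquad\eta_1=\chi,\qquad\eta_\infty=1.
\]
Here $\varepsilon\in\dT$ is the quadratic character of $X_*(T)$ whose kernel is the coroot lattice of the Levi quotient $J$. The centralizer of an involution in $\dG$ has type $B_4$ or $C_3A_1$. That of $\varepsilon$ contains a subsystem of type $B_3$, so it has type $B_4$. Hence all long roots of $\dG$ are trivial on $\varepsilon$.

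\begin{prop}\label{p:local}
The semisimple part of the local monodromy $g_x$ of $E=E_{\chi,\delta}$ at $x$ is conjugate to $\eta_x$.
\end{prop}
\begin{proof}
We work in the classical topology. Let $Z_V$ be the nearby cycles of $\IC_V\boxtimes\cK_{\eta_x}$ in Gaitsgory's degeneration \cite{Ga01} of $\Gr\times G/N$ to the $T$-torsor over the affine flag variety. Here $\cK_{\eta_x}$ is placed on $B/N$. Nearby cycles commute with proper direct images, so the nearby cycles of $\mathbf T_V(\cA_\delta)$ at $x$ are the convolution $\cA_\delta*Z_V$.

The trace of the $k$-th power of the monodromy on the stalks of $Z_V$ is constant along Schubert cells. We compute it at the $T$-fixed point of a cell, using a Milnor ball stable under the compact torus in $T$. Orbits of positive dimension contribute zero to this Lefschetz number, so only the $T$-fixed sections count. These are indexed by $\lambda\in X_*(T)$, and the section $\lambda$ specializes to the translation $[\lambda]$ in the affine Weyl group. Along this section $\IC_V$ has Euler characteristic $\dim V(\lambda)$, and the Kummer sheaf has monodromy $\lambda(\eta_x)^{\pm1}$. The sign is independent of $\lambda$, and we may ignore it because $-1\in W$.

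Under convolution with respect to the Euler characteristic, the indicator functions of the Schubert cells multiply as in the affine Weyl group. Our trace function is thus the element
\[
z_{V,k}=\sum_\lambda\dim V(\lambda)\,\lambda(\eta_x)^k\,[\lambda]
\]
of its group algebra. Let $f$ be the indicator function of the preimage in $\Bun_x$ of the open point. The stalkwise Euler characteristics of the $\cA_{\delta'}$ are all the same multiple of $f$, so
\begin{equation}\label{euler}
z_{V,k}\cdot f=a_{V,k}f,\qquad a_{V,k}=\sum_{\delta'}\tr\big(g_x^k\mid E(V)_{\delta,\delta'}\big).
\end{equation}

First take $x=1$. A simple affine reflection $s$ defines a $\PP^1$-fibration of $\Bun$. The automorphism group of the image of the open point acts on the fiber with an open orbit and finite generic stabilizer, so it has dimension one. By Lemma \ref{l:clean} it contains a torus. The open orbit is therefore $\Gm$, which has Euler characteristic zero, and $s\cdot f=-f$. Translations have even length, so they fix $f$. In particular $a_{V,0}=\dim V$, and this number does not depend on $x$.

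Now let $x$ be arbitrary. By \eqref{euler} with $k=0$, the $W$-invariant part of the group algebra of $X_*(T)$ acts on $f$ by evaluation at $1\in\dT$. So the translates of $f$ span a finite-dimensional space on which all $[\lambda]$ are unipotent. Then \eqref{euler} gives
\[
a_{V,k}=\tr(\eta_x^k\mid V)\quad\text{for every }\delta.
\]

It remains to pass to $E$. The representation ring of $\Aut(E)$ acts on the linear functionals on the Grothendieck group of $\cP'$. Choose an eigencharacter of this ring on the submodule generated by the length functional. It is given by evaluation at a semisimple element $h\in\Aut(E)\subset\dG$. By \eqref{eigen}, the element $\sum_{\mathcal E}\tr(g_x^k\mid\mathcal E)[E(V):\mathcal E]$ acts on this submodule by $a_{V,k}$. Therefore
\[
\tr(g_x^kh\mid V)=\tr(\eta_x^k\mid V)\quad\text{for all }V.
\]
Taking $k=0$ gives $h=1$, and then $k=1$ gives the proposition.
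\end{proof}

\subsection{Descent and global monodromy}

\begin{lemma}\label{l:inter}
Let $s=s_\alpha$ be a simple reflection. For $\delta\in\Pi$ put $\phi_s(\delta)=\delta^{\dot s}\otimes\alpha$, where $\delta^{\dot s}(a)=\delta(\dot s^{-1}a\dot s)$. Then $E_{\chi,\delta}\cong E_{s\chi,\phi_s(\delta)}$.
\end{lemma}
\begin{proof}
Consider the usual intertwining functor at the point $1$. On $G/N$ it is given by
\[
(I_s\cA)_g=H^*_c\big(\mathbb A^1_v,\cA_{gx_\alpha(v)\dot s}\big)[1].
\]
It is an equivalence $\cD(\chi)\to\cD(s\chi)$, and it commutes with the Hecke operators over $U$ and their factorization. By the uniqueness in \S\ref{sss:JY}, it suffices to show that $I_s\cA_\delta\cong\cA_{\phi_s(\delta)}$.

Take $g=1$. A computation in $\SL_2$ shows that $x_\alpha(v)\dot s$ lies in the open orbit exactly when $1+v^2\ne0$, and that it then lies in $J\alpha^\vee(\sqrt{1+v^2})N$. So $\cA_\delta$ gives a local system $\mathcal F$ on $\mathbb A^1-\{\pm i\}$. Its monodromy at each of $\pm i$ is a primitive $13$th root of unity times the action of a lift of $\alpha^\vee(-1)$. In particular $H^*_c(\mathcal F)$ is concentrated in degree $1$, and $I_s\cA_\delta$ is a simple object of $\cP(s\chi)$. An element $a\in\wt A$ acts on the line by $v\mapsto\alpha(a)v$, and it acts on $\mathcal F_0$ by $\delta^{\dot s}(a)$.

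If $\alpha$ is long, the center of $\wt A$ acts trivially on the line. It therefore acts on $H^1_c(\mathcal F)$ by the central character of $\delta^{\dot s}$, which is that of $\phi_s(\delta)$.

If $\alpha$ is short, the two monodromies are scalars by \S\ref{sss:A}. They are equal, since some element of $\wt A$ exchanges $\pm i$. Hence $\mathcal F\cong\mathcal F_0\otimes\mathcal L$ equivariantly, where $\mathcal L$ is the pullback of a nontrivial Kummer sheaf along $v\mapsto1+v^2$. The space $H^1_c(\mathcal L)$ is one-dimensional. Its invariants under $v\mapsto-v$ are the cohomology of that Kummer sheaf, which vanishes. So $\wt A$ acts on it by $\alpha$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:F4}]
Let $\chi$ satisfy \eqref{cchi}. The map $\phi=\phi_{s_1}\phi_{s_2}\phi_{s_3}\phi_{s_4}$ is an affine transformation of the torsor $\Pi$ with linear part $c$. Since $1-c$ is invertible, $\phi$ has a unique fixed point $\delta_0$. Put $E=E_{\chi,\delta_0}$. By Lemma \ref{l:inter} and \eqref{cchi}, we have $E\cong E_{\chi^a,\delta_0}$ for all $a$ prime to $13$.

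The stack $\wt\Bun$, its open point and the elements $\dot s$ are defined over $\QQ$. So the action of $\Gal_\QQ$ on $\Pi$ commutes with $\phi$ and fixes $\delta_0$. An element $\sigma\in\Gal_\QQ$ replaces $\chi$ by a power of $\chi$. Therefore
\begin{equation}\label{inv}
\sigma^*E\cong E\qquad\text{for all }\sigma\in\Gal_\QQ.
\end{equation}

Let $H\subset\dG$ be the monodromy group of $E$. It is reductive, and it is the Zariski closure of the group generated by local monodromies with $g_0g_1g_\infty=1$. By Proposition \ref{p:local} we may assume $g_1=\chi$, whose centralizer is $\dT$. The element $g_\infty$ is unipotent. It is nontrivial because $g_0$ is not conjugate to $g_1^{-1}$. Hence $H^\circ$ is not a torus.

Apply \eqref{inv} to an element $\sigma$ whose cyclotomic character is $b$ modulo $13$. Galois raises inertia generators to the power given by the cyclotomic character, up to conjugation. We thus obtain $n\in N_{\dG}(H)$ with $n\chi n^{-1}=\chi^b$ which preserves the $H$-conjugacy class of the semisimple part $\varepsilon'$ of $g_0$. The element $n$ normalizes $\dT$ and acts on it by $c$.

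An automorphism of a nonzero semisimple Lie algebra has a nonzero fixed vector. Applying this to $g_1$, we see that $(H\cap\dT)^\circ$ is nontrivial. It is $c$-stable, so $\dT\subset H$ by \S\ref{sss:cox}. The roots of $H^\circ$ then form a $c$-stable closed subsystem of rank $4$, in which the numbers of long roots and of short roots are divisible by $12$. The proper closed subsystems of rank $4$ are the following.
\[
\begin{array}{c|ccccccc}
&B_4&C_3A_1&A_2\wt A_2&A_3\wt A_1&B_2A_1^2&A_1^4&D_4\\\hline
\text{long}&24&8&6&12&8&8&24\\
\text{short}&8&12&6&2&4&0&0
\end{array}
\]
So either $H=\dG$ or $H^\circ$ has type $D_4$.

In the second case $g_1,g_\infty\in H^\circ$, so $H$ is connected. The element $\varepsilon'$ is $H$-conjugate to an element of $\dT$, necessarily in the $W$-orbit of $\varepsilon$. By \S\ref{sss:eps} it is central in $H$. Then $\varepsilon'$ is a nontrivial element of $\dT$ fixed by $c$, which is impossible. Hence $H=\dG$.

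As $\dG$ has trivial center, \eqref{inv} shows that each element of $\pi_1(U)$ acts on the geometric monodromy representation through conjugation by a unique element of $\dG(\Qlbar)$. This extends $E$ to $U$. The extension is continuous, since the conjugating element is determined by its effect on the logarithms of finitely many elements of the image.
\end{proof}

\section{Proofs of the main theorems}
In this section we treat the remaining simple factors and the center, and then combine the constructions.

\subsection{Types $G_2$, $F_4$ and $E_8$}

\sss{}\label{sss:fam}
Let $G$ be simple of one of these types, so that $G=\Aut(\mathfrak g)$. For every $\ell$ there is a $G$-local system $E$ on $U$, defined over $\QQ$, with Zariski dense geometric monodromy and with $E(\mathfrak g)$ geometric. For $F_4$ this is Theorem \ref{th:F4}. For $G_2$ and $E_8$ it is the main construction of \cite{Yun14a}.

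\begin{lemma}\label{l:fiber}
For all but finitely many closed points $x\in U$, the fiber $E_x$ is motivic.
\end{lemma}
\begin{proof}
Realize $E(\mathfrak g)$ geometrically as a constituent of $R^if_!\Qlbar$. Descend $f$ to a number field, and shrink $U$ so that this sheaf is lisse. Let $\mathcal H$ be the associated graded of its socle filtration under the geometric fundamental group. The fibers of $\mathcal H$ are motivic and its geometric monodromy group is reductive.

The Lie algebra of this group is a subsheaf of $\mathrm{End}(\mathcal H)$ defined over the number field, and geometrically it has $E(\mathfrak g)$ as a simple ideal. After enlarging the number field, this ideal is stable under the arithmetic fundamental group, which acts on it through $\Aut(\mathfrak g)=G$. Since the geometric monodromy of $E$ has trivial centralizer, it has at most one such extension. So the ideal is $E(\mathfrak g)$ arithmetically as well, and we conclude by \S\ref{sss:mot}.
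\end{proof}

\begin{prop}\label{p:exc}
Let $G=\prod_{i\in I}G_i$ be a product of simple groups of types $G_2$, $F_4$ and $E_8$, with a pinned action of a finite group $\Gamma$. Let $K$ be a number field. Every surjection $\Gal_K\to\Gamma$ lifts to a motivic homomorphism $\Gal_K\to G(\Qlbar)\rtimes\Gamma$ with Zariski dense image.
\end{prop}
\begin{proof}
The group $\Gamma$ acts by permuting the factors. Let $L/K$ be the given extension. The external product of the local systems of \S\ref{sss:fam} is a $\Gamma$-equivariant local system on $U^I_L$. It descends to a $G\rtimes\Gamma$-local system with dense monodromy on $X=U^I_L/\Gamma$.

The variety $X$ is a product of Weil restrictions of $U$, so it is open in an affine space over $K$. The image of $\pi_1(X)$ is a compact $\ell$-adic Lie group. By Hilbert irreducibility in the form of \cite[\S10.6]{Se89}, the specializations at a Zariski dense set of points of $X(K)$ have the same image. Choose such a point whose coordinates avoid the exceptions in Lemma \ref{l:fiber}. The specialization is motivic over $L$, hence over $K$.
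\end{proof}

\subsection{Tori}
Recall from \cite[Ch.~II, III]{Se68} that a Hodge--Tate character of $\Gal_K$ is attached to an algebraic Hecke character. Such characters $\psi_1,\dots,\psi_r$ have dense image in $\Gm^r$ if and only if their infinity types are linearly independent. If the largest CM subfield of $K$ has degree $2d$, the infinity types form a lattice of rank $d+1$. As motivic characters are Hodge--Tate, we obtain the following.

\begin{lemma}\label{l:torus}
For $K$ and $d$ as in Theorem \ref{th:connected}, the group $\Gm^r$ occurs over $K$ if and only if $r\le d+1$.
\end{lemma}

\begin{prop}\label{p:torus}
Let $L/K$ be a Galois extension of CM fields with group $\Gamma$. Let $\Gamma$ act on a torus $Z$ of dimension $r\le[K:\QQ]/2$. Then $\Gal_K\to\Gamma$ lifts to a motivic homomorphism $\Gal_K\to Z(\Qlbar)\rtimes\Gamma$ with Zariski dense image.
\end{prop}
\begin{proof}
The module $X^*(Z)$ embeds into $\ZZ[\Gamma]^r$, so $Z$ is an equivariant quotient of $(\Gm^\Gamma)^r$. Choose embeddings $\tau_1,\dots,\tau_r$ of $L$ lying over distinct infinite places of $K$. Let $\psi_j$ be an algebraic Hecke character of $L$ whose infinity type is a nonzero multiple of $\tau_j-\bar\tau_j$. The $\Gamma$-conjugates of the $\psi_j$ have linearly independent infinity types. Hence the induced representations $\mathrm{Ind}_L^K\psi_j$ define a motivic homomorphism to $(\Gm^\Gamma)^r\rtimes\Gamma$ with dense image.
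\end{proof}

\subsection{Connected groups}\label{ss:connected}

\sss{}\label{sss:goursat}
For a reductive group $G$, consider the central isogeny
\[
G'\times G''\times Z\to G^\circ.
\]
Here $Z$ is the connected center of $G^\circ$, the group $G''$ is the product of the factors of types $G_2$, $F_4$ and $E_8$, and $G'$ is the simply connected cover of the product of the other factors. No two of these three groups have a common simple or abelian factor in their Lie algebras. So a closed subgroup of the product which surjects onto each of them is the whole product.

\begin{lemma}\label{l:solv}
For $\Gamma=1$, the data $(\Lambda,\varphi)$ of \S\ref{sss:data} exist for $G'$ over every totally real field $F$.
\end{lemma}
\begin{proof}
For each simple factor, the following solvable subgroup of the Weyl group is transitive on the weights of the representations in \S\ref{sss:V}.
\begin{itemize}
\item In type $A_{n-1}$, the group generated by an $n$-cycle.
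\item In types $B_n$, $C_n$ and $D_n$, the group generated by an $n$-cycle and all sign changes in $W$.
\item In type $E_6$, a Sylow $3$-subgroup, since $27$ is a power of $3$.
\item In type $E_7$, the group $\{\pm1\}\times\mathrm{AGL}_1(8)$. Indeed, under $W(A_7)=S_8$ the weights are $\pm(e_i+e_j)$, and $\mathrm{AGL}_1(8)\subset S_8$ is doubly transitive.
\end{itemize}
Let $\Lambda\subset\wt W$ be the preimage of the product of these groups. It is solvable.

To obtain $\varphi$ we use a trick of Serre (see \cite{KM}). Write $\Lambda=\mathcal F/R$ with $\mathcal F$ free of finite rank, and put $\Lambda'=\mathcal F/R^2[R,R]$. Suppose that $x\in\mathcal F$ has order $2$ in $\Lambda$. The group $\langle x,R\rangle$ is free, so its map onto $\langle x,R\rangle/R=\ZZ/2$ lifts to $\ZZ/4$. The lift kills $R^2[R,R]$ but not $x^2$. Thus every involution of $\Lambda'$ maps to $1$ in $\Lambda$. By Shafarevich's theorem \cite[\S9.6]{NSW}, the finite solvable group $\Lambda'$ is a quotient of $\Gal_F$. We let $\varphi$ be the induced map to $\Lambda$.
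\end{proof}

\begin{proof}[Proof of Theorem \ref{th:connected}]
If $G$ occurs over $K$, so does its maximal torus quotient. Then $\dim Z(G)\le d+1$ by Lemma \ref{l:torus}.

Conversely, suppose that this inequality holds. A dense image in a connected group stays dense on restriction to an open subgroup, so we may replace $K$ by its largest CM subfield. Then $G'$ occurs over $K$ by Lemma \ref{l:solv} and Proposition \ref{p:min}. The group $G''$ occurs by Proposition \ref{p:exc}, and $Z$ occurs by Lemma \ref{l:torus}. We conclude by \S\ref{sss:goursat}.
\end{proof}

\subsection{The general case}\label{ss:general}

\begin{proof}[Proof of Theorem \ref{th:general}]
The stabilizer in $G$ of a pinning of $G^\circ$ meets every component of $G$. By \cite[Lemme 5.11]{BS} it contains a finite subgroup $\Gamma$ with the same property. Then $G$ is a quotient of $(G'\times G''\times Z)\rtimes\Gamma$, with pinned actions on $G'$ and $G''$, and it suffices to treat this group.

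Up to isomorphism there are only finitely many extensions of $\Gamma$ by the finite $\Gamma$-module $Z(G')$. Let $\wt\Gamma$ be their fiber product over $\Gamma$, and let $\wt W$ be the Tits group of $G'$. Embed $\wt W\rtimes\wt\Gamma$ in a large symmetric group $S_n$, and take a totally real $S_n$-extension of $\QQ$. Let $F$ be the fixed field of $\wt W\rtimes\wt\Gamma$. We may assume $[F:\QQ]\ge\dim Z$. Put $K=F(\sqrt{-1})$.

With $\Lambda=\wt W$ we are now in the situation of \S\ref{sss:data}, and the surjection $\Gal_K\to\Gamma=\Gal(L/K)$ factors through $\wt\Gamma$. None of these choices depends on $\ell$.

Let $\rho_\ell:\Gal_L\to G'(\Qlbar)$ be given by Proposition \ref{p:min}. Let $\mathcal G$ be the group of pairs $(\sigma,g)\in\Gal_K\times(G'(\Qlbar)\rtimes\Gamma)$ having the same image in $\Gamma$ and satisfying
\[
g\rho_\ell(\tau)g^{-1}=\rho_\ell(\sigma\tau\sigma^{-1})\qquad\text{for all }\tau\in\Gal_L.
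\]
By that proposition, $\mathcal G\to\Gal_K$ is surjective with kernel $Z(G')$. The graph of $\rho_\ell$ is a normal subgroup of $\mathcal G$. The quotient $\Gamma_\ell$ is an extension of $\Gamma$ by $Z(G')$, and $\mathcal G=\Gal_K\times_\Gamma\Gamma_\ell$.

The composition $\Gal_K\to\wt\Gamma\to\Gamma_\ell$ therefore gives a section of $\mathcal G\to\Gal_K$, and hence a homomorphism $\Gal_K\to G'(\Qlbar)\rtimes\Gamma$ lifting $\Gal_K\to\Gamma$. It agrees with $\rho_\ell$ on an open subgroup. So it is continuous and motivic, and it has dense image.

Propositions \ref{p:exc} and \ref{p:torus} give such lifts to $G''\rtimes\Gamma$ and $Z\rtimes\Gamma$. The three lifts define a motivic homomorphism
\[
\Gal_K\to(G'\times G''\times Z)(\Qlbar)\rtimes\Gamma,
\]
whose image is Zariski dense by \S\ref{sss:goursat}.
\end{proof}

\begin{thebibliography}{BLGGT}

\bibitem[ABPTV]{ABPTV} J.~Adams, D.~Barbasch, A.~Paul, P.~Trapa and D.~Vogan, \emph{Unitary Shimura correspondences for split real groups}, J. Amer. Math. Soc. 20 (2007).

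\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BG]{BG} R.~Bellovin and T.~Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).

\bibitem[BS]{BS} A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. 39 (1964).

\bibitem[BCE+]{BCE} G.~Boxer, F.~Calegari, M.~Emerton, B.~Levin, K.~Madapusi Pera and S.~Patrikis, \emph{Compatible systems of Galois representations associated to the exceptional group $E_6$}, Forum Math. Sigma 7 (2019).

\bibitem[DR]{DR} M.~Dettweiler and S.~Reiter, \emph{Rigid local systems and motives of type $G_2$}, Compos. Math. 146 (2010).

\bibitem[Fa24]{Fa24} J.~F\ae rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

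\bibitem[FKP]{FKP} N.~Fakhruddin, C.~Khare and S.~Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).

\bibitem[Ga01]{Ga01} D.~Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).

\bibitem[GLY]{GLY} R.~Guralnick, F.~L\"ubeck and J.~Yu, \emph{Rational rigidity for $F_4(p)$}, Adv. Math. 302 (2016).

\bibitem[HT]{HT} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem[HNY]{HNY} J.~Heinloth, B.-C.~Ng\^o and Z.~Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013).

\bibitem[JY]{JY} K.~Jakob and Z.~Yun, \emph{Euphotic representations and rigid automorphic data}, Selecta Math. 28 (2022).

\bibitem[KM]{KM} J.~Kl\"uners and G.~Malle, \emph{A database for field extensions of the rationals}, LMS J. Comput. Math. 4 (2001).

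\bibitem[KLM]{KLM} T.~Kr\"amer, D.~Litt and M.~Maculan, \emph{$E_6$-local systems from cubic threefolds}, arXiv:2604.20970.

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[Pa16]{Pa16} S.~Patrikis, \emph{Deformations of Galois representations and exceptional monodromy}, Invent. Math. 205 (2016).

\bibitem[Sch]{Sch} N.~Schappacher, \emph{Periods of Hecke characters}, Lecture Notes in Math. 1301, 1988.

\bibitem[Se68]{Se68} J.-P.~Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Se89]{Se89} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem[Se94]{Se94} J.-P.~Serre, \emph{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}, Proc. Sympos. Pure Math. 55, Part 1, 1994.

\bibitem[Ta19]{Ta19} S.~Tang, \emph{Algebraic monodromy groups of $l$-adic representations of $\Gal(\Qbar/\QQ)$}, Algebra Number Theory 13 (2019).

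\bibitem[Ta20]{Ta20} S.~Tang, \emph{Motivic Galois representations valued in Spin groups}, arXiv:2006.03585.

\bibitem[Yun14a]{Yun14a} Z.~Yun, \emph{Motives with exceptional Galois groups and the inverse Galois problem}, Invent. Math. 196 (2014).

\bibitem[Yun14b]{Yun14b} Z.~Yun, \emph{Rigidity in automorphic representations and local systems}, Current Developments in Mathematics 2013, Int. Press, 2014.

\end{thebibliography}
\end{document}
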